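\documentclass[11pt,leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\SL}{\mathrm{SL}_1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
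\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\coker}{coker}

\title{Higher commutativity of the Brown--Peterson spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a prime $p$, Basterra--Mandell proved that the Brown--Peterson spectrum $\BP$ is an $\E_4$-ring, while Lawson and Senger proved that it is not an $\E_{2p^2+4}$-ring. We show that $\BP$ admits an $\E_k$-ring structure for $k=\max(5,p+1)$. The bound of Basterra--Mandell is therefore sharp at no prime, and $\BP$ becomes arbitrarily commutative as $p$ grows. The proof builds a finite resolution of $\BP$ from the polynomial rings that Hahn--Raksit--Wilson obtained from Wilson spaces.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Brown--Peterson spectrum $\BP$ is the summand of $p$-local complex bordism that carries the universal $p$-typical formal group law. Complex bordism is an $\E_\infty$-ring, and May asked whether the same is true of $\BP$ \cite{May}. The answer is no: by theorems of Lawson for $p=2$ \cite{Lawson} and Senger for odd $p$ \cite{Senger}, there is no $\E_{2p^2+4}$-ring structure on $\BP$. What remains of the question is to understand the largest integer $k(p)$ for which $\BP$ is an $\E_{k(p)}$-ring; see \cite{LawsonSurvey} for a survey.

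Basterra--Mandell proved that $k(p)\ge4$ \cite{BM}. Earlier, Richter had given $\BP$ a $(2p^2+2p-2)$-stage structure in the sense of Robinson \cite{Richter}. Such a structure involves only boundedly many inputs, so it gives no $\E_k$-structure. To our knowledge, $4$ has remained the best lower bound at every prime. This leaves two basic questions: is $k(p)$ ever greater than $4$, and is it bounded independently of $p$? We answer both.

\begin{theorem}\label{main}
At every prime $p$, the homotopy ring spectrum $\BP$ admits the structure of an $\E_k$-ring, where $k=\max(5,p+1)$.
\end{theorem}

\begin{corollary}
For each $k$, the spectrum $\BP$ is an $\E_k$-ring at all primes $p\ge k-1$.
\end{corollary}

\begin{remark}
We do not determine $k(p)$. The known range is now $\max(5,p+1)\le k(p)\le 2p^2+3$.
\end{remark}

\subsection{Resolutions by Wilson spaces}

Hahn--Raksit--Wilson study ring spectra by resolving them with even $\E_\infty$-rings \cite{HRW}. Their supply of such rings comes from the spaces in the $\Omega$-spectrum of complex bordism \cite[\S3]{HRW}. The group ring of such a space has polynomial homology, yet it maps to even rings without obstruction, as a free algebra would. Quinn--Zhu have since used this idea to construct structured orientations \cite{QZ}.

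We use it to resolve a ring that is not yet known to exist. Let $A_0$ be a variant of the Thom spectrum $\mathrm{MW}$ of \cite{HRW}. This is an $\E_\infty$-ring whose homology is polynomial over $H_*\BP$. We kill the unwanted generators with a Wilson space, then kill the relations among them with the delooping of a Wilson space, and so on, as in Tate's resolution of a quotient ring \cite{Tate}. The result is a sequence
\[
A_0\to A_1\to\cdots\to A_s,\qquad A_j=A_{j-1}\otimes_{\Sph[W_j^{j-1}]}\Sph .
\]
If the first attaching map is an $\E_m$-map, then $A_j$ is an $\E_{m-j}$-ring. We prove that for $m=2s+4$ the process can be made to stop after $s$ steps, with $A_s\simeq\BP$.

For $s=1$ nothing more is needed, and we obtain an $\E_5$-structure. This case rests on the fact that the double bar construction on $H_*\BP$ is polynomial, a consequence of Steinberger's calculations that is central to \cite{BM}. Hahn--Wilson use the same phenomenon to construct $\E_3$-forms of $\BP\langle n\rangle$ \cite{HW}.

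\subsection{An orientation at height one}

For $s>1$ we must make sure that the first step kills no part of $\pi_*\BP$. We do this by keeping a map to an even $\E_\infty$-ring that sees all of $\pi_*\BP$ modulo $p$. The following is made precise in Lemma~\ref{iota} and Theorem~\ref{orientation}.

\begin{theorem}
Let $p\ge5$. There is a $K(1)$-local $\E_\infty$-ring $L$, with torsion-free homotopy in degrees divisible by $2p-2$, and there are maps of homotopy rings $A_0\to\BP\to L$, such that:
\begin{enumerate}
\item the map $\pi_*(\BP)/p\to\pi_*(L)/p$ is injective;
\item the composite $A_0\to L$ lifts to a map of $\E_{2p}$-rings.
\end{enumerate}
\end{theorem}

This lets us take $m=2p-2$ and $s=p-3$, so that $m-s=p+1$.

\begin{remark}
Johnson--Noel showed that Quillen's map $\MU\to\BP$ does not preserve power operations for $p\le13$ \cite{JN}. Our map $A_0\to\BP$ comes from an orientation congruent to Quillen's modulo $p^{p-1}$. We study it by the Thom isomorphism for $\E_k$-maps \cite{CM} and the logarithmic method of Ando--Hopkins--Rezk \cite{AHR}.
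\end{remark}

\subsection{Conventions}

\begin{enumerate}
\item All spectra, including the sphere $\Sph$, are $p$-local. We put $q=2p-2$ and call a spectrum \emph{sparse} if its homotopy lies in degrees divisible by $q$. We write $R[X]=R\otimes\Sigma^\infty_+X$. A \emph{ring map}, without qualification, is a map of homotopy ring spectra.
\item Homology has coefficients in $\F_p$ unless others are shown. We put $P=H_*\BP$, regarded as a subalgebra of the dual Steenrod algebra, and $\cP=H_*(\BP;\Zp)$.
\item $Q$ and $\Prim$ denote indecomposables and primitives. If $N$ is a graded vector space of a single parity, $S(N)$ is the polynomial algebra on $N$ in the even case and the exterior algebra in the odd case.
\item For an $\E_k$-ring $R$, the unit component of $\Omega^\infty R$ is denoted $\SL R$. For a connected $\E_k$-space $X$, we identify $\E_k$-maps $\Sph[X]\to R$ with pointed maps $B^kX\to B^k\SL R$.
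\item A relative tensor product of $\E_k$-rings is functorially an $\E_{k-1}$-ring, by Dunn additivity \cite[Theorem 5.1.2.2]{HA}. This applies to the bar construction $\F_p\otimes_C\F_p$ of an augmented $\E_k$-$\F_p$-algebra $C$. The homotopy of the bar construction is naturally a coalgebra, and a Hopf algebra when $k\ge2$ and $C$ is connected. We write $\sigma$ for the suspension from $Q\pi_*C$ to its primitives.
\end{enumerate}

\section{Wilson spaces}

This section collects what we need about the homology of Wilson spaces (\S\ref{s:prelim}) and about maps out of them (\S\ref{s:maps}). It ends with the ring from which the resolution starts (\S\ref{s:thom}).

\subsection{Preliminaries}\label{s:prelim}

\begin{definition}
A \emph{Wilson spectrum} is a direct sum $w$ of spectra $\Sigma^n\BP$, where $n$ runs over positive multiples of $q$, each occurring finitely often. For $i\ge0$ we put $W^i=\Omega^\infty\Sigma^iw$, so that $BW^i=W^{i+1}$. A class of degree $i+n$ in $H_*W^i$ is said to have \emph{stem} $n$. Each summand $\Sigma^n\BP$ contributes a spherical \emph{bottom class} of stem $n$ to every $H_*W^i$. The bottom classes are linearly independent and are compatible with $\sigma$.
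\end{definition}

\begin{theorem}[Wilson \cite{Wilson}; see also \cite{RW}]
The Hopf algebra $H_*(W^i;\Zp)$ is free of finite type over $\Zp$. For $i$ odd it is exterior on odd generators. For $i$ even it is bipolynomial: both it and its dual are polynomial on even generators.
\end{theorem}

Rationalizing, we see that the stems of the generators are positive multiples of $q$.

\begin{lemma}\label{susp}
\begin{enumerate}
\item For $i$ even, $\sigma:QH_*W^i\to QH_*W^{i+1}$ is bijective.
\item For $i$ odd, $\sigma:QH_*W^i\to\Prim H_*W^{i+1}$ is bijective.
\item For $i$ even, a decomposable primitive of $H_*W^i$ is the $p$th power of a primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the bar spectral sequence converging to $H_*W^{i+1}$. For $i$ even, its $E^2$-page is exterior on $\sigma QH_*W^i$. It collapses because the generators have filtration $1$, and the abutment is also exterior, which gives (1). For $i$ odd, the $E^2$-page is a divided power algebra on $\sigma QH_*W^i$. It collapses by parity, and its primitives are the classes of filtration $1$, which gives (2). A decomposable primitive is a $p$th power $b^p$ by \cite[\S4]{MM}, and $b$ is primitive because $H_*W^i\otimes H_*W^i$ is reduced.
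\end{proof}

\begin{recollection}
Dieudonn\'e theory \cite{Schoeller,Goerss} provides an exact functor $M$ from connected, evenly graded, bicommutative Hopf algebras over $\F_p$ to positively graded abelian groups with commuting operators $F$ and $V$. These operators respectively multiply and divide degrees by $p$. There are natural identifications $QH=\coker F$ and $\Prim H=\ker V$, and $F$ acts on primitives by the $p$th power. If $H$ has finite type, then $H$ is polynomial exactly when $F$ is injective, and its dual is polynomial exactly when $V$ is surjective.

We say that $F$ is \emph{injective below $\delta$} if it is injective on classes of degree less than $\delta/p$.
\end{recollection}

\begin{lemma}\label{exact}
Let $H'\xrightarrow{a}H\xrightarrow{b}H''$ be maps of bipolynomial Hopf algebras with trivial composite. Suppose that the sequence of primitives is exact in degrees below $\delta\le\infty$. Then the following hold below $\delta$.
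\begin{enumerate}
\item $F$ is injective on $\coker M(a)$.
\item The kernel of $V$ on $\coker M(b)$ is $\coker\Prim(b)$.
\item If $F$ is injective on $\coker M(b)$, then $QH'\to QH\to QH''$ is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the complex $M(H')\to M(H)\to M(H'')$, placed in degrees $2,1,0$. There are short exact sequences of complexes
\[
0\to\Prim\to C\xrightarrow{V}C\to0,\qquad 0\to C\xrightarrow{F}C\to Q\to0 .
\]
The first shows that $V$ is injective on $H_1(C)$ below $\delta$. Since $V$ lowers degrees, $H_1(C)$ vanishes there. Hence $\coker M(a)$ embeds in $M(H'')$ in that range, which proves (1). Statements (2) and (3) now follow from the two long exact sequences.
\end{proof}

\subsection{Maps out of Wilson spaces}\label{s:maps}

In \cite{HRW}, obstructions to mapping out of a Wilson space vanish by parity. Our targets have homotopy in both parities, so we use torsion-freeness instead.

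\begin{definition}
A simply connected $p$-local space $Y$ is \emph{unobstructed} if its homotopy groups are torsion-free and it admits a map to a connected loop space that is injective on homotopy groups.
\end{definition}

\begin{lemma}\label{lift}
If $Y$ is unobstructed, then every map $W^m\to\tau_{\le d}Y$ lifts to $Y$.
\end{lemma}

\begin{proof}
Let $Y\to Y'$ be a map as in the definition. The obstruction to lifting one stage lies in
\[
H^{d+2}(W^m;\pi_{d+1}Y)=\operatorname{Hom}(H_{d+2}(W^m;\Zp),\pi_{d+1}Y).
\]
This group injects into $H^{d+2}(W^m;\pi_{d+1}Y'\otimes\mathbb Q)$. The obstruction vanishes there, because the rational $k$-invariants of a loop space are zero. Now continue up the Postnikov tower.
\end{proof}

\begin{proposition}\label{adjust}
Let $R$ be an $\E_k$-ring with $k\ge2$, let $m\ge k$, and let $Y\to B^k\SL R$ be a map with $Y$ unobstructed. For $g:W^m\to Y$, write $g_*:H_*W^{m-k}\to H_*R$ for the induced map. For $d>0$, let $h$ be the composite $\pi_{d+k}Y\to\pi_dR\to H_dR$.
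\begin{enumerate}
\item In degrees at most $d$, the map $g_*$ depends only on the projection of $g$ to $\tau_{\le d+k}Y$.
\item Given $g$ and a linear map $c:H_{d+k}W^m\to\operatorname{im}(h)$, there is a map $g'$ that agrees with $g$ in $\tau_{<d+k}Y$ and satisfies $g'_*=g_*+c\circ\sigma^k$ in degree $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $g_*$ factors through $H_*\SL R$, which agrees with $H_*(\tau_{\le d}\SL R)$ in degrees at most $d$. This proves (1).

Since $H_*(W^m;\Zp)$ is free, $c$ lifts to a class $\tilde c\in H^{d+k}(W^m;\pi_{d+k}Y)$. Let $\tilde c$ act on the map $W^m\to\tau_{\le d+k}Y$, and lift the result to $g'$ by Lemma~\ref{lift}. After looping $k$ times, the two maps to $\tau_{\le d}\SL R$ differ by multiplication by
\[
W^{m-k}\xrightarrow{\Omega^k\tilde c}K(\pi_{d+k}Y,d)\to\tau_{\le d}\SL R .
\]
This map is zero on reduced homology below degree $d$, and its contribution to $H_dR$ is $c\circ\sigma^k$.
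\end{proof}

\subsection{A sparse Thom spectrum}\label{s:thom}

\begin{lemma}\label{free}
Let $R$ be a connective, homotopy commutative ring of finite type, with $\pi_0R=\Zp$ and a ring map $\BP\to R$. Suppose that $H_*(R;\Zp)$ is torsion-free. Then $\pi_*R$ is free over $\BP_*$, and $R\to\F_p$ induces a retraction $H_*R\to P$. Moreover, the subspace
\[
K(R):=\ker(QH_*R\to QP)
\]
is the Hurewicz image of $\pi_{>0}R$.
\end{lemma}

\begin{proof}
The Atiyah--Hirzebruch spectral sequence collapses, so $\BP_*R=\BP_*\BP\otimes_{\BP_*}\pi_*R$ is free over $\BP_*$. The ideal $(p,v_1,v_2,\dots)$ is invariant, so
\[
\operatorname{Tor}^{\BP_*}(\F_p,\BP_*R)\cong P\otimes\operatorname{Tor}^{\BP_*}(\F_p,\pi_*R).
\]
It follows that $\pi_*R$ is free and that $H_*R$ has a $P$-basis of Hurewicz images. The basis elements of positive degree map to zero in the dual Steenrod algebra. This gives the remaining claims.
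\end{proof}

\begin{definition}\label{defA}
Let $w_0=\Sigma^q\BP\oplus v$, where $v$ is any Wilson spectrum, possibly zero. Let $\ell$ be the connective Adams summand, and consider
\[
w_0\to\Sigma^q\BP\to\Sigma^q\ell\subseteq\bigoplus_{a=1}^{p-1}\Sigma^{2a}\ell=\mathrm{bu}.
\]
We define $A$ to be the Thom spectrum of the resulting infinite loop map $W_0^0\to\BU_{(p)}$. It is an $\E_\infty$-ring with an $\E_\infty$-map to $\MU$.
\end{definition}

\begin{proposition}\label{propA}
There is a ring map $\BP\to A$, which may be chosen to be a section of any given ring map $A\to\BP$. The ring $A$ satisfies the hypotheses of Lemma~\ref{free}, and $H_*A\cong P\otimes S(K(A))$.
\end{proposition}

\begin{proof}
The map $W_0^0\to\Omega^\infty\Sigma^q\ell$ has a section, since the target has even cells and the fiber has even homotopy. The generators of $H_*\BU$ in degrees divisible by $q$ come from the factor $\Omega^\infty\Sigma^q\ell$. Hence $QH_*A\to QH_*\MU$ is onto in those degrees, and $H_*A\to P$ is onto.

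The even comodule algebra $H_*A$ is therefore an extended $P$-comodule, and the Adams spectral sequence shows that $\pi_*A$ is even, just as for $\MU$ \cite[\S3.1]{Ravenel}. Thus $A$ is complex orientable and receives a ring map from $\BP$. Every ring endomorphism of $\BP$ is an equivalence, so we may correct this map to a section. The last statements hold because $H_*(A;\Zp)\cong H_*(W_0^0;\Zp)$ is polynomial.
\end{proof}

\section{An $\E_{2p}$-orientation}\label{s:orientation}

In this section $p\ge5$. We define a ring map from $A$ to a $K(1)$-local $\E_\infty$-ring (\S\ref{s:def}), prove a divisibility property of its characteristic series (\S\ref{s:div}), and deduce that it is an $\E_{2p}$-map (\S\ref{s:deloop}).

\subsection{Defining the orientation}\label{s:def}

\begin{notation}
Let $\Bbbk$ be the perfect closure of the rational function field $\F_p(\tau_1,\tau_2,\dots)$. Let $O=\mathrm W(\Bbbk)$, and let $u\in O^\times$ be the Witt vector $(1,\tau_1,\tau_2,\dots)$. Let $E$ be the Lubin--Tate spectrum of the multiplicative group over $\Bbbk$ \cite{GH}. It is an $\E_\infty$-$\mathrm{KU}$-algebra with $\pi_*E=O[\beta^{\pm1}]$. We put $L=E^{h\mu_{p-1}}$, a sparse $\E_\infty$-ring that is a retract of $E$ as a spectrum.

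Write $\cS=E^0(\CP)=O[[T-1]]$, where $T$ is the tautological line bundle. The $K(1)$-local power operation $\psi$ is the Frobenius on $O$ and satisfies $\psi(T)=T^p$. Put
\[
D=T\frac{d}{dT},\qquad a_i=\frac{\psi^i(u)}{u^{p^i}} .
\]
Then $D\psi=p\psi D$, and $a_{i+1}=\psi(a_i)a_1^{p^i}$.
\end{notation}

\begin{lemma}\label{iota}
There is a ring map $\iota:\BP\to L$ whose degree zero coordinate $y\in\cS$ satisfies
\[
\log T=\sum_{i\ge0}a_i\,y^{p^i}/p^i .
\]
We have $\iota(v_1)\equiv\beta^{p-1}$ modulo $p$, and $\BP_*/p\to\pi_*(L)/p$ is injective. In particular, $\pi_*\iota$ is injective with torsion-free cokernel.
\end{lemma}

\begin{proof}
The standard orientation of the Adams summand gives a coordinate $y_0$ with $\log T=\sum y_0^{p^i}/p^i$. There is a ring map $O\to\mathrm W(O)$ with ghost components $\psi^i$, whose composite with $\mathrm W(O)\to\mathrm W(\Bbbk)$ is the identity. Multiply the image of $u$ by the Teichm\"uller lift of $u^{-1}$. We obtain a Witt vector $(1,t_1,t_2,\dots)\in\mathrm W(O)$ with ghost components $a_i$ and with $t_i\equiv\tau_i$ modulo $p$. Put $t_0=1$, and define $y$ by requiring that $y_0$ be the formal sum of the terms $t_iy^{p^i}$. This $p$-typical coordinate has the stated logarithm and defines $\iota$. For the Hazewinkel generator we have $\iota(v_1)=a_1\beta^{p-1}$, and $a_1\equiv1$ modulo $p$.

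Modulo $p$, the map $\pi_*\iota$ factors as
\[
\BP_*/p\xrightarrow{\eta_R}E(1)_*\BP/p=\F_p[v_1^{\pm1}][t_1,t_2,\dots]\to\pi_*(L)/p .
\]
The second map is injective because the $\tau_i$ are algebraically independent. The first is flat by Landweber exactness, and a flat map from a domain to a nonzero ring is injective.
\end{proof}

\begin{construction}\label{gamma}
Let $x\in\BP^2(\CP)$ be the standard coordinate, and let $\partial=\log_{\BP}'(x)^{-1}\,d/dx$ be the invariant derivation. Hazewinkel's recursion gives
\[
\log'_{\BP}(x)\equiv\sum_{i\ge0} v_1^{(p^i-1)/(p-1)}x^{p^i-1}\pmod p .
\]
We may therefore choose a homogeneous series $r\in\BP_*[[x]]$ with $v_1r\equiv\partial x-1$ modulo $p$. The series $p^{p-1}\partial^{p-1}r$ has degree zero; let $\epsilon$ be obtained from it by removing the constant term. Then $x\exp(\epsilon)$ has coefficients in $\BP_*$, and we let $\gamma:\MU\to\BP$ be the ring map given by this coordinate.
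\end{construction}

\begin{theorem}\label{orientation}
The composite $\varphi:A\to\MU\xrightarrow{\gamma}\BP\xrightarrow{\iota}L$ lifts to a map of $\E_{2p}$-rings.
\end{theorem}

\subsection{A divisibility property}\label{s:div}

From now on $r$ and $\epsilon$ denote the images of these series in $\cS$, normalized to degree zero by powers of $\beta$. Thus
\[
r\equiv Dy-1\pmod p,\qquad D\epsilon=p^{p-1}D^pr .
\]
Put
\[
G=\frac{y\exp(\epsilon)}{T-1}\in\cS^\times,\qquad\lambda=\frac1p\log\frac{G^p}{\psi(G)}\in\cS .
\]

\begin{proposition}\label{div}
We have $D\lambda\in D^p\cS$.
\end{proposition}

The proof compares $\psi$ with a second lift of Frobenius by a Taylor expansion. This is a standard device in crystalline cohomology, and the integrality of framing for the dilogarithm \cite{SVW} is a related statement.

\begin{proof}
Let $\cE$ be the $p$-completion of $\cS[1/y]$, and put $\kappa=Dy/y\in\cE^\times$. Then $D=\kappa\,y\,d/dy$ and $\kappa^{-1}=\sum a_iy^{p^i}$. We have
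\begin{equation}\label{Dlambda}
D\lambda=(1-\psi)\frac{DG}{G}=(1-\psi)\kappa+(1-\psi)D\epsilon-(1-\psi)\frac{T}{T-1}.
\end{equation}
The ring $\cE$ is the direct sum of $\cS$ and the completed span of the negative powers of $T-1$. Both summands are stable under $D$. So it suffices to show that \eqref{Dlambda} lies in $D^p\cE$.

The last term is, up to sign, $(T+\dots+T^{p-1})/(T^p-1)$. It lies in $\sum_{a=1}^{p-1}T^a\psi(\cE)$. The formula $D(T^a\psi f)=T^a\psi((a+pD)f)$ shows that $D$ maps this subgroup onto itself. Hence the last term lies in $D^p\cE$. The middle term is
\begin{equation}\label{middle}
(1-\psi)D\epsilon=D^p\bigl(p^{p-1}r-\psi(r)/p\bigr).
\end{equation}

To treat the first term, let $\phi$ be the continuous ring endomorphism of $\cE$ that agrees with $\psi$ on $O$ and sends $y$ to $a_1y^p$. The recursion for the $a_i$ gives
\[
\phi(\log T)=p\log T-py,\qquad\phi(\kappa^{-1})=\kappa^{-1}-y .
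\]
It follows that
\begin{equation}\label{taylor}
\phi(f)=\sum_{k\ge0}\frac{(-py)^k}{k!}\,\psi(D^kf),\qquad(1-Dy)\,\phi(\kappa)=\kappa .
\end{equation}
Indeed, the two sides of the first formula are continuous ring endomorphisms that agree on $O$ and on $T$.

For $0\le j\le p-1$, define
\[
h_j=\sum_{k\ge0}\frac{p^k}{j!\,k!\,(j+k+1)}\,(-y)^{j+k+1}\,\psi(D^k\kappa)\in\cE[1/p].
\]
For $k\ge1$, the $p$-adic valuation of $p^k/k!$ is at least $(3k+1)/4$, and that of $j+k+1$ is at most $\lfloor\log_p(p+k)\rfloor$. Thus the coefficients tend to zero, and all are integral except the one with $(j,k)=(p-1,0)$. Since $y^p\equiv\psi(y)$ and $(p-1)!\equiv-1$ modulo $p$, we obtain
\begin{equation}\label{pole}
h_{p-1}\equiv-\frac{y^p\psi(\kappa)}{p!}\equiv\frac{\psi(Dy)}p\equiv\frac{1+\psi(r)}p\pmod{\cE}.
\end{equation}
Differentiating and using \eqref{taylor}, we find
\[
Dh_j=-Dy\,\frac{(-y)^j}{j!}\,\phi(\kappa)+\sum_{k\ge1}\frac{k}{j+k}\,\frac{p^k(-y)^{j+k}}{j!\,k!}\,\psi(D^k\kappa).
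\]
For $j\ge1$, the series $h_{j-1}$ is the same sum taken over $k\ge0$, with $j/(j+k)$ in place of $k/(j+k)$. Applying \eqref{taylor} again gives
\[
Dh_0=(1-\psi)\kappa,\qquad Dh_j+h_{j-1}=\frac{(-y)^j}{j!}\,\kappa\quad(j\ge1).
\]

Next we solve the second recursion integrally, starting from $b_0=0$. The equation $Db_j+b_{j-1}=(-y)^j\kappa/j!$ reads
\[
y\frac{db_j}{dy}=\frac{(-y)^j}{j!}-b_{j-1}\sum_{i\ge0}a_iy^{p^i}.
\]
By induction, each exponent of $y$ on the right is congruent modulo $p$ to one of $1,\dots,j$. For $j\le p-1$ these exponents are units, so there is a solution $b_j\in\cS$ with the same exponents.

Now $D(h_j-b_j)=-(h_{j-1}-b_{j-1})$, and therefore $(1-\psi)\kappa=D^p(h_{p-1}-b_{p-1})$. Add \eqref{middle}. By \eqref{pole}, the non-integral terms cancel up to the constant $1/p$, which $D$ kills.
\end{proof}

\subsection{Delooping}\label{s:deloop}

An additive class in $\widetilde E^0(\BU)$ is determined by its restriction to $\CP$. For $\nu\in\cS$ with $\nu(1)=0$, let $\theta_\nu:\BU\to\Omega^\infty E$ be the additive class that restricts to $\nu$.

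\begin{lemma}\label{loops}
The map $\theta_\lambda$ is a $2p$-fold loop map.
\end{lemma}

\begin{proof}
By Proposition~\ref{div}, we may write $\lambda=D^{p-1}\nu-(D^{p-1}\nu)(1)$ with $\nu(1)=0$. For $\nu=T^a-1$, the class $\theta_\nu$ is the $a$th Adams operation, which multiplies the Bott class by $a$. By linearity and continuity, it follows for every $\nu$ that $\Omega^2\theta_\nu$ restricts to $\theta_{D\nu-(D\nu)(1)}$ on the base component. Hence $\theta_\lambda$ is obtained by looping $\theta_\nu$ a total of $2p-2$ times.

It remains to see that $\theta_\nu$ is a double loop map. The map $\Sigma^2\CP\to\mathrm{BSU}$ is split injective on integral homology, and both spaces have even cells. So $\nu$ extends to a class in $\widetilde E^0(\mathrm{BSU})$. The double loop of this class is additive, and so it is $\theta_\nu$.
\end{proof}

\begin{recollection}
For a $K(1)$-local $\E_\infty$-ring $R$ at an odd prime, there is a natural map of spectra $\operatorname{Log}:\mathrm{gl}_1R\to R$. On finite complexes it is given by $f\mapsto\frac1p\log(f^p/\psi f)$ \cite[Theorem 1.9]{Rezk}. On $\pi_{2n}E\cong O$, for $n>0$, it is $1-p^{n-1}\psi$, which is bijective when $n\ge2$. Hence $\operatorname{Log}:\tau_{\ge1}\mathrm{gl}_1L\to\tau_{\ge1}L$ is an equivalence.
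\end{recollection}

\begin{proof}[Proof of Theorem~\ref{orientation}]
There is an $\E_\infty$-map $\varphi_1:A\to L$. Indeed, the obstruction is a map $w_0\to\Sigma\mathrm{gl}_1L$ from a spectrum with even cells to one with odd homotopy. By the Thom isomorphism, $\varphi$ is the product of $\varphi_1$ with a map $\varphi/\varphi_1:W_0^0\to\SL L$. The Thom diagonal is an $\E_\infty$-map, so it suffices to show that $\varphi/\varphi_1$ is a $2p$-fold loop map (cf.\ \cite{CM}).

We may check this after applying $\operatorname{Log}$. Since $L$ is a retract of $E$, we may also pass to $E$. Let $\varphi_0:A\to\MU\to E$ be given by the Todd orientation, which is an $\E_\infty$-map \cite{Joachim}. Then
\[
\operatorname{Log}(\varphi/\varphi_1)=\operatorname{Log}(\varphi/\varphi_0)+\operatorname{Log}(\varphi_0/\varphi_1),
\]
and the last term is an infinite loop map. The class $\varphi/\varphi_0$ is pulled back from the multiplicative class on $\BU$ with characteristic series $G$. (The other convention for the Todd orientation multiplies $G$ by $T$, which does not change $\lambda$.) So $\operatorname{Log}(\varphi/\varphi_0)$ is the pullback of $\theta_\lambda$ along an infinite loop map, and Lemma~\ref{loops} applies.
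\end{proof}

\section{The resolution of $\BP$}

We now prove Theorem~\ref{main}. We construct all but the last stage of the resolution (\S\ref{s:partial}), study how much exactness survives delooping (\S\ref{s:exact}), and then choose the last stage (\S\ref{s:last}).

\subsection{Partial resolutions}\label{s:partial}

\begin{notation}
We treat two cases at once: either $p$ is arbitrary and $s=1$, or $p\ge5$ and $s=p-3$. Put $m=2s+4$. In the first case $m-s=5$. In the second, $m=q$ and $m-s=p+1$.

Let $A_0=A$ be as in Definition~\ref{defA}, and fix a ring map $\BP\to A_0$. If $s>1$, we take it to be a section of $A\to\MU\xrightarrow{\gamma}\BP$, and we regard $\varphi$ as an $\E_{m+1}$-map by Theorem~\ref{orientation}. The case $s=1$ makes no use of \S\ref{s:orientation}.
\end{notation}

\begin{construction}\label{tower}
Let $1\le j\le s$. Suppose given an $\E_{m-j+1}$-ring $A_{j-1}$, a Wilson spectrum $w_j$, and a map
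\[
g_j:W_j^m\to B^{m-j+1}\SL A_{j-1}.
\]
We regard $g_j$ also as an $\E_{m-j+1}$-map $\Sph[W_j^{j-1}]\to A_{j-1}$, and form the $\E_{m-j}$-ring
\[
A_j=A_{j-1}\otimes_{\Sph[W_j^{j-1}]}\Sph .
\]
The diagonal of $W_j^{j-1}$ gives a coaction $\Delta:A_j\to A_j[W_j^j]$, which is an $\E_{m-j}$-map. Composing with $A_j\to\F_p$, we obtain an $\E_{m-j}$-map
\[
e_j:\F_p\otimes A_j\to\F_p[W_j^j].
\]
For $j=0$ we let $e_0$ be the Thom isomorphism.

Put $H_j^i=H_*W_j^i$. Iterating the bar construction on $e_{j-1}\circ g_j$ gives maps
\[
d_j^i:H_j^i\to H_{j-1}^i\qquad(j-1\le i\le m)
\]
that commute with $\sigma$. They are algebra maps for $i<m$, and Hopf algebra maps for $j\le i<m$. The composite of $e_j$ with the bar construction on $\F_p\otimes g_j$ factors through $(\F_p\otimes A_{j-1})\otimes_{\F_p\otimes A_{j-1}}\F_p=\F_p$. Therefore $d_j^j\circ e_j$ is trivial, and so are the composites $d_j^i\circ d_{j+1}^i$.

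When $H_*(A_{j-1};\Zp)$ is torsion-free, we put $K_{j-1}=K(A_{j-1})$, as in Lemma~\ref{free}. Since $g_j$ becomes trivial in $\F_p$, it induces a map
\[
f_j:QH_j^{j-1}\to K_{j-1}.
\]
\end{construction}

\begin{lemma}\label{tor}
Suppose that $H_*(A_{j-1};\Zp)$ is torsion-free, that $H_*A_{j-1}\cong P\otimes S(K_{j-1})$, and that $f_j$ is surjective with kernel $N$. Then the bar spectral sequence for $H_*A_j$ collapses at
\[
E^2=\begin{cases}P\otimes\Lambda(\sigma N),&j\text{ odd},\\ P\otimes\Gamma(\sigma N),&j\text{ even},\end{cases}
\]
and $e_j$ induces an injection $\F_p\otimes_PH_*A_j\to H_j^j$.
\end{lemma}

\begin{proof}
Put $H=H_j^{j-1}$, and let $H'\subseteq H$ be generated by lifts of a basis for a complement of $N$. Then $H_*A_{j-1}\cong P\otimes H'$, and $\bar H=H\otimes_{H'}\F_p$ is isomorphic to $S(N)$. The quotient map $H_*A_{j-1}\to H_*A_{j-1}\otimes_{H'}\F_p=P$ is the retraction of Lemma~\ref{free}, which kills the augmentation ideal of $H$. By change of rings,
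\[
E^2=\operatorname{Tor}^H(H_*A_{j-1},\F_p)\cong P\otimes\operatorname{Tor}^{\bar H}(\F_p,\F_p).
\]
For $j$ odd, this algebra is generated in filtration at most $1$. For $j$ even, it lies in even total degrees. In either case the spectral sequence collapses.

On $E^2$-pages, the composite of $e_j$ with $\operatorname{Tor}^H(\F_p,\F_p)\to\operatorname{Tor}^{\bar H}(\F_p,\F_p)$ is reduction modulo the augmentation ideal of $P$. The spectral sequence for $H_j^j$ also collapses, so the injectivity follows.
\end{proof}

\begin{definition}
Let $0\le j\le s-1$. A \emph{partial resolution of length $j$} is a sequence $A_0\to\cdots\to A_j$ as in Construction~\ref{tower} such that:
\begin{enumerate}
\item for $1\le i\le j$, the homology $H_*(A_{i-1};\Zp)$ is torsion-free and $f_i$ is surjective;
\item if $j\ge1$, the composite $\varphi\circ g_1:W_1^m\to B^m\SL L$ is null.
\end{enumerate}
\end{definition}

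\begin{proposition}\label{structure}
In a partial resolution of length $j$, the following hold.
\begin{enumerate}
\item $H_*(A_j;\Zp)$ is torsion-free, and $H_*A_j\cong P\otimes S(K_j)$.
\item The map $e_j$ embeds $K_j$ in $QH_j^j$. If $j\ge1$, its image is the kernel of $Qd_j^j$.
\end{enumerate}
In particular, $K_j$ lies in degrees $j+n$ with $n$ a positive multiple of $q$. We again call $n$ the stem.
\end{proposition}

\begin{proof}
The case $j=0$ is Proposition~\ref{propA}. Let $j\ge1$, so that $p\ge5$, and assume the result for $j-1$. Then Lemma~\ref{tor} applies.

We first prove torsion-freeness. For $j$ even, $H_*A_j$ is even and of finite type, which suffices. Let $j$ be odd. There is a retraction of rings $H_*(A_{j-1};\Zp)\to\cP$ that kills the reduced homology of $W_j^{j-1}$:
\begin{itemize}
\item For $j=1$, use the map induced by $\gamma$. It has the required property because $\varphi\circ g_1$ is null and $\cP$ injects into $\pi_*L\otimes\mathbb Q$.
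\item For $j>1$, send integral lifts of the generators $K_{j-1}$ to zero. The generators of $H_*(W_j^{j-1};\Zp)$ also go to zero, as their degrees are not divisible by $q$.
\end{itemize}
So the $0$-line of the $E^2$-page of the integral bar spectral sequence has $\cP$ as a retract. It reduces to $P$ modulo $p$, and hence equals $\cP$ by Nakayama's lemma. Since this is torsion-free, every class on the mod $p$ $1$-line lifts to the integral $1$-line, where it is a permanent cycle. These classes and $P$ generate $H_*A_j$. Thus $H_*(A_j;\Zp)\to H_*A_j$ is onto, and its source is torsion-free.

Next let $Z\subseteq H_j^j$ be the Hopf kernel of $d_j^j$. The image of $e_j$ is a subcomodule of $H_j^j$ on which $d_j^j$ is trivial, so it lies in $Z$. By Lemma~\ref{susp} and the inductive hypothesis, $\Prim Z=\sigma N$. The dual of $Z$ is thus a graded-commutative algebra generated by the dual of $\sigma N$. This bounds the Poincar\'e series of $Z$ by that of $\Lambda(\sigma N)$ or $\Gamma(\sigma N)$. By Lemma~\ref{tor}, $e_j$ induces an isomorphism $\F_p\otimes_PH_*A_j\cong Z$.

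As a Hopf subalgebra of $H_j^j$, the algebra $Z$ is exterior or polynomial. Lifting its generators gives $H_*A_j\cong P\otimes Z$ and $K_j\cong QZ$. This finishes the proof of (1).

For $j$ odd, $QZ=\sigma N=\ker Qd_j^j$. For $j$ even, consider $H_j^j\to H_{j-1}^j\to H_{j-2}^j$. The sequence of primitives is the suspension of
\[
QH_j^{j-1}\to QH_{j-1}^{j-1}\to QH_{j-2}^{j-1},
\]
which is exact by (2) for $j-1$ and the surjectivity of $f_j$. By Lemma~\ref{exact}(1), $F$ is injective on the cokernel of $M(d_j^j)$. It is also injective on the image. The snake lemma now shows that $0\to QZ\to QH_j^j\to QH_{j-1}^j$ is exact.
\end{proof}

\begin{proposition}\label{unobstructed}
In a partial resolution of length $j$, the space $B^{m-j}\SL A_j$ is unobstructed.
\end{proposition}

\begin{proof}
Its homotopy is torsion-free by Proposition~\ref{structure} and Lemma~\ref{free}. For $j=0$ it is an infinite loop space. So let $j\ge1$, in which case $m=q$.

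We claim that $\varphi$ extends to $\E_{m-i}$-maps $A_i\to L$ for all $i\le j$. To pass from $A_i$ to $A_{i+1}$, we need a nullhomotopy of the composite $W_{i+1}^m\to B^{m-i}\SL L$. For $i=0$ one exists by hypothesis. For $0<i<q$, the source has free homology in degrees divisible by $q$, while the target has homotopy in degrees congruent to $-i$. Every such map is null.

Composing with $\Delta$ gives an $\E_{m-j}$-map $A_j\to L[W_j^j]$. Its target is an $\E_\infty$-ring, so it suffices to prove that this map is injective on rational homology. Let $\rho:H_*(A_j;\Zp)\to\cP$ be the retraction that kills integral lifts of the generators $K_j$. Since $L$ is sparse, $A_j\to L$ induces $\iota\circ\rho$ on rational homology, and $\iota$ is injective there. Finally,
\[
(\rho\otimes1)\Delta:H_*(A_j;\Zp)\to\cP\otimes H_*(W_j^j;\Zp)
\]
is a map of free graded $\cP$-modules of finite type. Its base change to $\F_p$ is the injection of Lemma~\ref{tor}, so it is injective.
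\end{proof}

\begin{proposition}\label{exist}
There is a partial resolution of length $s-1$.
\end{proposition}

\begin{proof}
Given one of length $j<s-1$, we extend it. For $j\ge1$, put $Y=B^{m-j}\SL A_j$. For $j=0$, let $Y$ be the fiber of $B^m\SL A_0\to B^m\SL L$. This fiber is a loop space because $\varphi$ is an $\E_{m+1}$-map. Its homotopy is torsion-free, because the kernel and cokernel of $\pi_*\varphi$ are so by Lemmas~\ref{free} and~\ref{iota}. Thus $Y$ is unobstructed in both cases.

The map $\pi_*Y\to K_j$ is onto. For $j\ge1$ this is Lemma~\ref{free}. For $j=0$, note in addition that a class in $\pi_{>0}A_0$ can be moved into the kernel of $\varphi$ by subtracting a class from $\pi_{>0}\BP$, whose mod $p$ Hurewicz image is zero.

Let $w_{j+1}$ have one summand $\Sigma^n\BP$ for each element of stem $n$ in a basis of $K_j$. The bottom classes stay linearly independent under $\sigma^{m-j}$. Applying Proposition~\ref{adjust} in each degree in turn, we find a map $W_{j+1}^m\to Y$ for which $f_{j+1}$ carries the bottom classes to the chosen basis.
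\end{proof}

\subsection{Exactness after delooping}\label{s:exact}

Fix a partial resolution of length $s-1$, a Wilson spectrum $w_s$, and a map $g_s$. Throughout this subsection we assume that \emph{$f_s$ is bijective in stems less than $n$}. We put $H_{s+1}^i=\F_p$.

\begin{lemma}\label{range}
For $1\le j\le s$ and $\min(j,s-1)\le i\le2j+1$, the sequence
\[
(*)_j^i\qquad\qquad QH_{j+1}^i\to QH_j^i\to QH_{j-1}^i
\]
is exact in stems less than $n$. In particular, $Qd_s^i$ is injective in those stems for $s-1\le i\le m-3$.
\end{lemma}

\begin{proof}
All claims in this proof concern stems less than $n$. We use induction on $i$. The case $i=\min(j,s-1)$ follows from Proposition~\ref{structure}(2) and the hypotheses on $f_1,\dots,f_s$. For larger odd $i$, the sequence $(*)_j^i$ is isomorphic to $(*)_j^{i-1}$ by Lemma~\ref{susp}(1).

Let $i$ be larger and even. By Lemma~\ref{susp}(2) and $(*)_j^{i-1}$, the corresponding sequence of primitives is exact. By Lemma~\ref{exact}(3), it suffices to show that $F$ is injective on $\coker M(d_j^i)$. If $j\ge2$, then $j-1\le i-1\le2j-1$, so $(*)_{j-1}^{i-1}$ is exact, and Lemma~\ref{exact}(1) gives what we want.

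There remains the case $j=1$, $i=2$. Since $F$ commutes with $V$ and $V$ lowers degrees, it suffices to show that $F$ is injective on the kernel of $V$ in $\coker M(d_1^2)$. By Lemma~\ref{exact}(2), this kernel is
\[
\coker\Prim(d_1^2)\cong\sigma^2\bigl(QH_*A_0/K_0\bigr)\cong\sigma^2QP .
\]
Let $z_t\in P$, for $t\ge1$, be the conjugate Milnor generator of degree $2p^t-2$ (the square of the conjugate Milnor generator when $p=2$). Choose a lift $\tilde z_t\in H_*A_0\cong H_0^0$. Let $\mathrm Q$ be the Dyer--Lashof operation that is the $p$th power on classes of degree $2p^t$. Steinberger proved that $\mathrm Qz_t=z_{t+1}$ in the dual Steenrod algebra \cite[III.2.2--2.3]{BMMS}. Dyer--Lashof operations commute with suspension, with the Thom isomorphism, and with the map to the dual Steenrod algebra. Hence $(\sigma^2\tilde z_t)^p=\sigma^2\mathrm Q\tilde z_t$ represents $\sigma^2z_{t+1}$. So $F$ is injective on $\sigma^2QP$.
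\end{proof}

Proposition~\ref{adjust} lets us change $f_s$ at will, except on classes that die under $\sigma^{m-s+1}$. The next result says that no change is needed on those.

\begin{proposition}\label{key}
In stem $n$, the map $f_s$ is injective on the kernel of $\sigma^{m-s+1}:QH_s^{s-1}\to H_s^m$.
\end{proposition}

\begin{proof}
Let $a$ be a nonzero class of stem $n$ with $f_s(a)=0$. By Lemma~\ref{susp}(2), it suffices to show that the image of $a$ in $QH_s^i$ is nonzero for all $i\le m-1$.

Suppose not, and take the least $i$ for which the image vanishes. By Lemma~\ref{susp}, $i$ is even, and the suspension of $a$ in $H_s^i$ is $b^p$ for a nonzero primitive $b$. The stem of $b$ is less than $n$. Since $f_s(a)=0$, we have $d_s^i(b)^p=0$. As $H_{s-1}^i$ is polynomial, $d_s^i(b)=0$. By Lemma~\ref{susp}(2), $b$ is then the suspension of a nonzero element in the kernel of $Qd_s^{i-1}$. But $i-1\le m-3$, so this contradicts Lemma~\ref{range}.
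\end{proof}

\subsection{The last stage}\label{s:last}

\begin{proposition}\label{last}
There is a partial resolution of length $s-1$, a Wilson spectrum $w_s$, and a map $g_s$ for which $f_s$ is bijective.
\end{proposition}

\begin{proof}
Start with the partial resolution of Proposition~\ref{exist} and with $w_s=0$. Put $k=m-s+1$. For $n=q,2q,\dots$ in turn, we suppose that $f_s$ is bijective in stems less than $n$, and make it bijective in stem $n$. Its source and target vanish in stems that are not positive multiples of $q$.

We have two ways of enlarging our data.
\begin{itemize}
\item We may add a summand $\Sigma^n\BP$ to $w_s$, extending $g_s$ by the projection. This increases the dimension of the source of $f_s$ in stem $n$ by one.
\item We may add a summand $\Sigma^n\BP$ to $w_{s-1}$, extending $g_{s-1}$ (or the map to $\mathrm{bu}$, if $s=1$) by the projection. The result is again a partial resolution, with $A_{s-1}$ replaced by $A_{s-1}[\Omega^\infty\Sigma^{n+s-1}\BP]$, and we compose $g_s$ with the inclusion. This increases the dimension of $K_{s-1}$ in stem $n$ by one.
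\end{itemize}
Neither affects lower stems. After finitely many such moves, the source and target of $f_s$ have the same finite dimension in stem $n$.

By Proposition~\ref{key}, there is now a linear isomorphism $f'$ in stem $n$ that agrees with $f_s$ on the kernel of $\sigma^k$. The difference $f'-f_s$ factors through $\sigma^k$ and takes values in $K_{s-1}$, which consists of Hurewicz images. The space $Y=B^k\SL A_{s-1}$ is unobstructed by Proposition~\ref{unobstructed}. So Proposition~\ref{adjust} lets us alter $g_s$ to achieve $f_s=f'$ in stem $n$.

The changes made at stage $n$ affect neither $\tau_{<m+n}W_s^m$, nor $\tau_{<m+n}Y$, nor the map between them. The construction therefore converges to Wilson spectra $w_{s-1}$ and $w_s$ and a map $g_s$. By Proposition~\ref{adjust}(1), the resulting $f_s$ is bijective in every stem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the data of Proposition~\ref{last} and form the $\E_{m-s}$-ring $A_s$. By Proposition~\ref{structure}, Lemma~\ref{tor} applies with $N=0$. It shows that the ring map $\BP\to A_0\to A_s$ is an isomorphism on mod $p$ homology. Both spectra are $p$-local, connective, and of finite type, so this map is an equivalence of homotopy rings. The case $s=1$ gives an $\E_5$-structure at every prime, and the case $s=p-3$ gives an $\E_{p+1}$-structure for $p\ge5$.
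\end{proof}

\end{document}
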